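# Dynamical clusters of a hard-sphere gas at all times: the Flory equation and the giant cluster

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bodineau, Gallagher, Saint-Raymond and Simonella proved that, for a short time, the dynamical clusters of a hard-sphere gas converge in the Boltzmann–Grad limit to a solution of a coagulation equation. We remove the restriction on time. At every time, the law of the finite clusters is an explicit functional of the limiting one-particle density, and it solves a Flory equation. For positive initial densities, the remaining particles form a single giant cluster, which appears at a finite time. In dimensions two and three, combined with the theorem of Deng, Hani and Ma, this gives a deterministic limit on the whole regular lifespan of the Boltzmann solution.

## 1. Introduction

### 1.1 The model

Let $d\ge2$, $\mathbb D=\mathbb T^d\times\mathbb R^d$ and $\mu=\varepsilon^{1-d}$. Hard spheres of diameter $\varepsilon$ move on $\mathbb T^d$ with elastic collisions. The initial configuration $Z=(z_i)_{i\le\mathcal N}$, $z_i=(x_i,v_i)$, has the grand canonical law
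$$
\frac1{\mathcal Z}\frac{\mu^N}{N!}\prod_{i\le N}f^0(z_i)\prod_{i<j}\mathbf 1_{|x_i-x_j|>\varepsilon}\;dZ_N .
$$
Throughout, $f^0$ is a continuous probability density with $f^0\le C_0M$, where $M(v)$ is a normalized centred Maxwellian.

A *$t$-cluster* is a connected component of the graph joining the particles that collide during $[0,t]$. We identify a cluster $\lambda$ with its family of trajectories, and write $|\lambda|$ for its size and $\mathcal E_\lambda$ for its kinetic energy. Set
$$
\pi^\varepsilon_s=\frac1\mu\sum_i\delta_{z_i(s)},\qquad \Pi_t^\varepsilon=\frac1\mu\sum_{t\text{-clusters }\lambda}\delta_\lambda .
$$
Let $L_1(t)\ge L_2(t)$ be the two largest cluster sizes. As in [1], a *test function* $H$ is a measurable symmetric function of finite families of trajectories that is continuous for uniform convergence.

### 1.2 Previous results

- Bodineau, Gallagher, Saint-Raymond and Simonella [1, Theorem IV.3] proved that $\Pi_t^\varepsilon(H)$ converges in probability when $|H|\le C(|\lambda|+\mathcal E_\lambda)$. As in Lanford's theorem [2], $t$ must be a small fraction of the mean free time. Assuming $d+1$ spatial derivatives of $f^0$, they showed that the limit solves a coagulation equation.
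- Deng, Hani and Ma [3,4] derived the Boltzmann equation on the whole lifespan of a regular solution. Recent preprints treat tori of dimension $d\ge4$ [5], Gaussian fluctuations on that lifespan [6], and singular data for short times [7]. These theorems concern the states of the particles, not the components of the collision graph.
- Gabrielov, Keilis-Borok, Sinai and Zaliapin [8] observed numerically that a giant cluster appears at a critical time. Patterson, Simonella and Wagner [9] derived a formula for the cluster distribution heuristically and left its proof open. For stochastic Kac models, the cluster equation and gelation are treated in [10,11].

To my knowledge, [1] remains the best result on the cluster law of the deterministic gas, and no giant cluster has been proved to exist for it.

### 1.3 Results

Fix any $T<\infty$. By conservation of mass and energy, the random measures $\mathfrak m^\varepsilon=ds\,\pi_s^\varepsilon$ on $[0,T]\times\mathbb D$ are tight. Call a sequence $\varepsilon\to0$ *convergent* if, with the systems realized on one probability space, $\mathfrak m^\varepsilon$ converges weakly in probability. By the theorems of Prokhorov and Skorokhod, every sequence has a convergent subsequence. We will see that the limit has a density $f(s,x,v)$, possibly random. Put
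$$
R[f](s,x,v)=c_d\int|v-u|\,f(s,x,u)\,du,\qquad c_d=\int_{\mathbb S^{d-1}}(e_1\cdot\omega)_+\,d\omega .
$$

A *limit cluster* of size $n$ is specified by:

- a tree on $\{1,\dots,n\}$ with ordered edges $\{a_k<b_k\}$, $1\le k<n$;
- times $\Theta=(\tau_1<\dots<\tau_{n-1})$ and unit vectors $\Omega=(\omega_k)$;
- initial velocities $V$ and a point $y\in\mathbb T^d$.

At time $\tau_k$ the velocities of $a_k,b_k$ scatter with direction $\omega_k$. Otherwise the motion is free. Positions are fixed by $x_1(0)=y$ and $x_{a_k}(\tau_k)=x_{b_k}(\tau_k)$. On limit clusters with all $\tau_k\in(0,t)$, define, summing over sizes and trees,
$$
\nu_t(d\lambda)=\frac1{n!}\prod_af^0(z_a(0))\prod_kB_k\;dy\,dV\,d\Theta\,d\Omega,\qquad B_k=\big((v_{a_k}-v_{b_k})(\tau_k^-)\cdot\omega_k\big)_+ ,
$$
$$
\Upsilon_t(d\lambda)=e^{-\Lambda_t(\lambda)}\nu_t(d\lambda),\qquad \Lambda_t(\lambda)=\sum_{a\in\lambda}\int_0^tR[f](s,z_a(s))\,ds. \tag{1}
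$$
Define the density $g$ of particles in finite clusters, and the missing mass $\theta$, by
$$
\int\phi\,g(t)=\Upsilon_t\Big(\sum_a\phi(z_a(t))\Big),\qquad \theta(t)=1-\Upsilon_t(|\lambda|).
$$

**Theorem 1.** Along any convergent sequence, the following hold for every $t\le T$.

**(a)** $\Pi_t^\varepsilon(H)\to\Upsilon_t(H)$ in probability for every bounded test function $H$. On the event $\{\theta(t)=0\}$, this holds whenever $|H|\le C(|\lambda|+\mathcal E_\lambda)$.

**(b)** One has $g\le f$. For bounded $H$ vanishing on large clusters, the Flory equation holds:
$$
\begin{aligned}
\Upsilon_t(H)=\Upsilon_0(H)&+\frac12\int_0^t\!d\tau\!\int\Upsilon_\tau(d\lambda)\Upsilon_\tau(d\lambda')\,d\omega\sum_{a\in\lambda,\,b\in\lambda'}\delta(x_a-x_b)\big((v_a-v_b)\cdot\omega\big)_+H(\lambda\wedge\lambda')\\
&-\int_0^t\!d\tau\!\int\Upsilon_\tau(d\lambda)\,H(\lambda)\sum_{a\in\lambda}R[f](\tau,z_a).
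\end{aligned}\tag{2}
$$
Here states are taken at time $\tau$, and $\lambda\wedge\lambda'$ is the cluster created by the collision $(a,b,\tau,\omega)$. If $\theta(t)=0$, then $g=f$ on $[0,t]$. In that case (2) is the closed coagulation equation of [1], and $f$ is a mild solution of the Boltzmann equation on $[0,t]$.

**(c)** There are $t_0,C>0$, depending only on $d,C_0,M$, such that $\theta(t)=0$ for $t\le t_0$ and $\theta(t)\ge1-C/\log t$ for $t\ge3$. Moreover $\int_0^T\!\int gR[f]\le2$.

**Theorem 2.** Suppose also that $f^0>0$. Along any convergent sequence and for every $t\le T$,
$$
L_1(t)/\mu\to\theta(t),\qquad L_2(t)/\mu\to0\qquad\text{in probability}.
$$
The function $\theta$ is nondecreasing, and it is almost surely continuous at each fixed $t$.

Neither theorem assumes anything about solutions of the Boltzmann equation. For instance, in every dimension and for every admissible $f^0>0$, one cluster contains a fraction at least $1-2C/\log t$ of the gas at time $t\ge3$, with probability tending to one.

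When a regular solution exists, it identifies $f$.

**Corollary 3.** Let $d\in\{2,3\}$. Suppose the Boltzmann equation has a solution $f$ on $[0,T]$ with datum $f^0$ and $f+|\nabla_xf^0|\le Ae^{-\beta|v|^2}$ for some $A,\beta>0$. Then Theorem 1 holds as $\varepsilon\to0$, without subsequences, with this deterministic $f$. So does Theorem 2 if $f^0>0$.

If $f^0>0$ and the hypothesis holds for every $T$, then $\theta$ is continuous and there is $t_c\in(0,\infty)$ with the following properties.

- For $t\le t_c$, the convergence theorem and the coagulation equation of [1] hold, and $L_1(t)=o(\mu)$.
- For $t>t_c$, there is exactly one giant cluster, and the convergence statement of [1] fails for $H=|\lambda|$.

Thus $[0,t_c]$ is the exact range of validity of the theorem of [1], and (1) proves the formula predicted in [9], in the periodic grand canonical setting, on both sides of $t_c$. We do not extend the exponential-moment estimates of [1], and we do not describe trajectories inside the giant cluster.

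### 1.4 Method

As in the heuristics of [9], the weight of a cluster is its tree weight times the probability that the rest of the gas avoids it. The main new step is Proposition 6. It shows that a test path meets the gas according to a Poisson law over any time interval, and its proof does not use propagation of chaos.

We borrow the tree parametrization from [1], the principle of transferring superexponential estimates from equilibrium from [12], velocity averaging from [13], and the counting of trifurcations from [14].

## 2. Trees and a priori bounds

We use two elementary facts.

**(F1)** The $r$-neighbourhood of a polygonal path of length $\ell$ has volume at most $c_dr^{d-1}\ell+Cr^d$.

**(F2)** Under $dw\,d\omega$, with $w$ in a centred ball, each of the vectors
$$w,\qquad (w\cdot\omega)\omega,\qquad w-(w\cdot\omega)\omega,\qquad w-2(w\cdot\omega)\omega$$
has an absolutely continuous law. Indeed, each law is rotation invariant and has an absolutely continuous modulus. Up to sign, these are the differences among the four velocities of a collision with incoming relative velocity $w$.

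Call a configuration *connected* if, evolving alone, it forms a single $t$-cluster. On connected configurations of size $n$, put
$$\nu_t^\varepsilon=\frac{\mu^{n-1}}{n!}(f^0)^{\otimes n}\,dZ_n .$$
The form of the initial law gives, for $F\ge0$,
$$
\frac1\mu\,\mathbb E\sum_{\lambda\subset Z\text{ connected}}F(\lambda,Z\setminus\lambda)=\int\nu_t^\varepsilon(d\lambda)\,\mathbb E\big[\mathbf 1_{Z\cup\lambda\text{ has no initial overlap}}\,F(\lambda,Z)\big]. \tag{3}
$$
Following [1], parametrize a connected configuration by $y=x_1(0)$, by $V$, and by the pairs, times and directions of the $n-1$ collisions that join previously distinct clusters.

**Lemma 4.** (i) In these parameters, $\nu_t^\varepsilon$ has density at most $C_n|V|^{n-1}M^{\otimes n}(V)$. Also $\nu_t^\varepsilon(|\lambda|=n)\le C^nt^{n-1}$.

(ii) In almost every limit cluster, particles meet only at the prescribed collisions. The density of $\nu_t^\varepsilon$ converges a.e. to that of $\nu_t$. For $\nu_t$-a.e. $\lambda$ and small $\varepsilon$, the hard-sphere trajectory with the same parameters is
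$$
\lambda^\varepsilon:\quad x_a^\varepsilon(s)=x_a(s)+\varepsilon\zeta_a,\qquad\text{where }\zeta_1=0,\quad \zeta_{b_k}-\zeta_{a_k}=\omega_k .
$$

*Proof.* (i) Subclusters evolve autonomously until they merge. So, given $V$ and the earlier parameters, $(\tau_k,\omega_k)$ determines
$$
x_{b_k}(0)-x_{a_k}(0)=\varepsilon\omega_k-\int_0^{\tau_k}(v_{b_k}-v_{a_k})\,ds .
$$
The Jacobian is $\varepsilon^{d-1}B_k$, with $B_k$ computed from the actual velocities. The density is therefore given by the formula for $\nu_t$, evaluated on the actual trajectory and restricted to the parameters that occur.

Energy conservation gives $B_k\le2|V|$ and $\sum_{a_k<b_k}\int B_k\,d\omega_k\le c_dn^{3/2}|V|$. Integrating from the last edge to the first bounds the mass by
$$
\frac{C_0^n\,(c_dn^{3/2}t)^{n-1}}{n!\,(n-1)!}\int|V|^{n-1}M^{\otimes n}\,dV\le C^nt^{n-1}.
$$

(ii) The free flights and collisions of a limit cluster form a tree under incidence. Take flights of two different particles. They are joined by a chain of flights with velocities $u_0,\dots,u_m$, through distinct collisions at times $s_1,\dots,s_m$. They can meet at time $s$ only if
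$$
\sum_{k=1}^m(u_k-u_{k-1})(s-s_k)\in\mathbb Z^d. \tag{4}
$$
If $m=1$ and $s\ne s_1$, then $u_1-u_0$ lies on a rational line. This is a null event by (F2).

If $m\ge2$, consider the later of the first two collisions in the chain. The flight $u_1$ enters it, and its partner comes from a subcluster not yet connected to it. Conditionally on the velocities at the earlier collision, the relative velocity and direction at the later one are therefore absolutely continuous. By (F2), $u_1-u_0$ and $u_2-u_1$ are linearly independent for a.e. $(V,\Omega)$. Then (4) confines a rank-two affine function of $(s_1,s_2)$ to the countable union of lines $\mathbb Z^d+\mathbb R(u_m-u_0)$. This is again a null event.

Discard these null sets and grazing collisions. For small $\varepsilon$, the shifted paths then have no further contacts. By induction on $k$, the parameters occur exactly when all $B_k>0$, and the trajectory is then $\lambda^\varepsilon$. Continuity of $f^0$ concludes the proof. ∎

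Since $\mathcal Z\ge1$, Liouville's theorem and energy conservation bound the law of the gas at any time $s$ by
$$
\frac{(C_0\mu)^N}{N!}M^{\otimes N}dZ_N. \tag{5}
$$
Hence $\mathbb E\exp\big(\mu\pi_s^\varepsilon(\phi)\big)\le\exp\big(C_0\mu\int e^\phi M\big)$. Write $\mathsf M(B)=\int_BM\,dx\,dv$. Taking $\phi=\mathbf 1_B\log(1/\mathsf M(B))$ gives
$$
\mathbb P\big(\pi_s^\varepsilon(B)\ge\eta\big)\le e^{2C_0\mu}\,\mathsf M(B)^{\eta\mu}. \tag{6}
$$

**Lemma 5.** For small $\varepsilon$, each of the following statements holds with probability at least $1-2e^{-\mu}$.

1. $\sup_s\pi_s^\varepsilon(1+|v|^2)\le C_1$.
2. Given $\eta>0$ and a fixed interval of length $\delta\le\delta(\eta)$, at most $\eta\mu$ particles collide during it.
3. Given $\eta>0$, a time $s$ and a deterministic $\zeta\in\mathbb T^d$, at most $\eta\mu$ particles $i$ admit an $i'\ne i$ with $|x_i(s)-x_{i'}(s)-\zeta|\le r$. Here $r=\varepsilon^{1-1/(2d)}$, and the estimate is uniform in $s,\zeta$.

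*Proof.* For 1, take $\phi=1+c|v|^2$ with $c$ small, and use conservation of energy.

For 2, start from (5), decompose into the clusters of the interval, and drop their mutual avoidance. Lemma 4(i), with $M$ in place of $f^0$, gives
$$
\mathbb E\,e^{L\#\{\text{colliding particles}\}}\le\exp\Big(C_0\mu+\mu\sum_{n\ge2}(Ce^L)^n\delta^{n-1}\Big).
$$
Take $L=(C_0+2)/\eta$, and then $\delta$ so small that the sum is at most $1$.

For 3, failure produces a forest with $m=\lceil\eta\mu/2\rceil$ edges, each satisfying $x_i-x_{i'}\in\pm\zeta+B(0,r)$. On $\{\mathcal N\le C_1\mu\}$, (5) bounds the probability of this by
$$
e^{C_0\mu}\big(eC_1^2\mu^2/m\big)^m(Cr^d)^m\le e^{C_0\mu}\big(C\varepsilon^{1/2}/\eta\big)^m. \qquad∎
$$

Convergence in probability can be checked along subsequences. We therefore assume from now on that $\mathfrak m^\varepsilon$ converges almost surely and that $\sum e^{-\mu}<\infty$. Each statement of Lemma 5 then holds eventually, almost surely.

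Apply (6) with $\eta=(2C_0+1)/\log(1/\mathsf M(B))$ to finite unions $B$ of open rational boxes. Use Fubini and Fatou in $s$, and then outer regularity. This shows that the limit of $\mathfrak m^\varepsilon$ has a density $f$. Almost surely, for a.e. $s$ and all Borel sets $B$,
$$
\int(1+|v|^2)f(s)\le C_1,\qquad\int_Bf(s)\le\frac C{\log(e/\mathsf M(B))}. \tag{7}
$$
By Cauchy–Schwarz, for $|v|\le K$ and $E\subset\mathbb T^d$,
$$
\int_ER[f](s,x,v)\,dx\le C_K\,\varpi(|E|),\qquad\varpi(u)=\big(\log(e/u)\big)^{-1/2}. \tag{8}
$$

## 3. Test paths see a Poisson gas

A *probe* is a finite family of continuous piecewise affine paths $q_a:[0,T]\to\mathbb T^d$, together with vectors $\zeta_a$. We require $q_a(s)\ne q_b(s)$ for $a\ne b$ and a.e. $s$. Write $q_a^\varepsilon=q_a+\varepsilon\zeta_a$.

For $\xi=(y,w)$ in $\Xi=\mathbb T^d\times\{|w|\le K\}$, probe particle $a$ follows the path $q_a^\varepsilon(s)+y+ws$. It does not act on the gas. We equip $\Xi$ with Lebesgue measure.

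Fix $\rho\ge1$ and finitely many pairs $(a_\sigma,J_\sigma)$, each consisting of a probe particle and a time interval. Let $S_\sigma$ be sets of gas particles such that the sets $\{a_\sigma\}\times J_\sigma\times S_\sigma$ are disjoint. Let $X_\sigma(\xi)$ count the particles of $S_\sigma$ that come within $\rho\varepsilon$ of $a_\sigma$ during $J_\sigma$.

**Proposition 6.** Almost surely, the following holds for every subsequence and every choice of the sets $S_\sigma$. If $\mu^{-1}\sum_{i\in S_\sigma}ds\,\delta_{z_i(s)}\to f_\sigma$ weakly, then for all $\phi\in L^1(\Xi)$ and all integers $k_\sigma\ge0$,
$$
\int_\Xi\phi\prod_\sigma\mathbf 1_{X_\sigma=k_\sigma}\longrightarrow\int_\Xi\phi\prod_\sigma e^{-\Lambda_\sigma}\frac{\Lambda_\sigma^{k_\sigma}}{k_\sigma!},
$$
where
$$
\Lambda_\sigma(\xi)=\rho^{d-1}\int_{J_\sigma}R[f_\sigma]\big(s,\;q_{a_\sigma}(s)+y+ws,\;\dot q_{a_\sigma}(s)+w\big)\,ds .
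$$

The sets $S_\sigma$ may depend arbitrarily on the whole history of the gas. The null set is built from countably many explicit events that depend measurably on the probe, so Fubini's theorem applies to families of probes.

*Proof.* By the continuity theorem for generating functions, it suffices to show that
$$
\int\phi\prod_\sigma(1-\alpha_\sigma)^{X_\sigma}\to\int\phi\,e^{-\sum_\sigma\alpha_\sigma\Lambda_\sigma}\qquad\text{for all }\alpha_\sigma\in[0,1]. \tag{9}
$$
We may take $\phi$ in a countable family of functions bounded by $1$ whose span is dense in $L^1$.

**Step 1. Reduction to straight obstacles.** Fix a rational $\eta_0>0$. Cut $[0,T]$ into short deterministic slices, including among the cut points the breakpoints of the probe and the endpoints of the $J_\sigma$. In each slice, discard the particles that collide in it or have speed above $\eta_0^{-1/2}$.

By Lemma 5 and Cauchy–Schwarz, at each time
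$$
\frac1\mu\sum_{i\text{ discarded}}(1+|v_i|)\le C_*\sqrt{\eta_0}. \tag{10}
$$
By (F1), the set of $\xi$ for which the probe meets a discarded particle has measure at most $C_*\sqrt{\eta_0}+o(1)$. Constants written $C_*$ are independent of $\eta_0$. Other constants may depend on it.

An *obstacle* $j$ is a triple $(I,a,i)$ consisting of a slice $I=[s_0,s_1]$, a probe particle and a retained gas particle. There are at most $C\mu$ obstacles. Each carries the segment
$$
\gamma_j(s)=x_i(s)-q_a^\varepsilon(s)=\bar x_j+u_j(s-s_0),\qquad s\in I .
$$
The point $o_j=(\bar x_j,u_j)$ lies in a fixed bounded set. For given $(I,a)$, it is a deterministic translate of $z_i(s_0)$. Put $\alpha_j=\alpha_\sigma$ if $a=a_\sigma$, $I\subset\overline{J_\sigma}$ and $i\in S_\sigma$, and put $\alpha_j=0$ if there is no such $\sigma$.

Round $o_j$ to a grid of mesh $\varepsilon^2$. Let $A_j$ be the set of $\xi$ for which $y+ws$ comes within $\rho\varepsilon$ of the rounded segment during $I$. Rounding changes this set by measure $O(\varepsilon^d)$, hence by $O(\varepsilon)$ in total over all obstacles.

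Take the slices so short that a line enters the ball around a segment at most once. Parametrizing by the time and point of entry gives, for $|G|\le1$ supported in $\Xi$,
$$
\mu\int_{A_j}G=\Phi_IG(o_j)+O(\varepsilon), \tag{11}
$$
where
$$
\Phi_IG(x,u)=\rho^{d-1}\int_Ids\int d\omega\,dw\,\big((u-w)\cdot\omega\big)_+\,G\big(x+u(s-s_0)+\rho\varepsilon\omega-ws,\;w\big).
$$
In particular, $|A_j|\le C/\mu$.

**Step 2. Two obstacles are rarely met together.** We claim that
$$
\frac1\mu\sum_j\iota_j\to0,\qquad\text{where }\iota_j=\mu\max_{l\ne j}|A_j\cap A_l| . \tag{12}
$$
Let $r$ be as in Lemma 5. Call $s\in I$ *bad* for $j$ if it is within $r$ of an endpoint of $I$, or if another obstacle of that slice is within $r$ of $\gamma_j$ at time $s$.

The total measure of bad times, summed over $j$, is $o(\mu)$. For obstacles coming from different gas particles, this follows from Lemma 5(3) with $\zeta=q_a^\varepsilon(s)-q_b^\varepsilon(s)$, by Fubini and dominated convergence. For obstacles coming from the same gas particle, it follows from $q_a(s)\ne q_b(s)$.

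Suppose $s$ is not bad, and the line through $(s,\gamma_j(s))$ with velocity $w$ comes within $3\rho\varepsilon$ of $\gamma_l$ at time $s'$. Then $|s'-s|\ge cr$ and
$$
w=u_l+\frac{e+k}{s'-s}+O(\varepsilon/r).
$$
Here $e$ is a fixed lift of $\gamma_l(s)-\gamma_j(s)$, with $\gamma_l$ extended affinely, and $k\in\mathbb Z^d$ is bounded. So $w$ lies within $C\varepsilon/r$ of one of boundedly many lines. By (11),
$$
\iota_j\le C\,|\{\text{bad times for }j\}|+C(\varepsilon/r)^{d-1}+C\varepsilon ,
$$
which proves (12).

By (12), the set of $\xi$ for which a probe particle meets the same retained particle in two slices has measure $o(1)$. Thus, up to an error $C_*\sqrt{\eta_0}+o(1)$, the left side of (9) equals $\int\phi\,G_1$, where
$$
G_p=\prod_j(1-p\alpha_j\mathbf 1_{A_j}).
$$

**Step 3. A small set of obstacles can bias only a few others.** Let $\chi_h$ be a smooth, even, nonnegative mollifier at scale $h$, acting on $y$. For $|G|\le1$ we have the averaging estimate
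$$
\|\Phi_I(G-G*\chi_h)\|_{L^2(dx\,du)}^2\le Ch, \tag{13}
$$
with $u$ restricted to a bounded set. Indeed, the $k$-th Fourier coefficient in $x$ of $\Phi_IG$ has modulus at most
$$
C\int|\widehat G(k,w)|\min\big(1,|k\cdot(u-w)|^{-1}\big)\,dw .
$$
By Cauchy–Schwarz, its square has $u$-integral at most $C(1+|k|)^{-1}\int|\widehat G(k,w)|^2dw$. Since $|1-\widehat{\chi_h}(k)|^2\le Ch|k|$, (13) follows from Plancherel's theorem.

Let $\kappa=1/(8d)$, and let $h=h(\varepsilon)\to0$ satisfy $h\ge\varepsilon^\kappa$. Then $\Phi_I(G*\chi_h)(o_j)=\int G\psi_j$, where
$$
\psi_j(y,w)=\rho^{d-1}\int_Ids\int d\omega\,\big((u_j-w)\cdot\omega\big)_+\,\chi_h\big(\gamma_j(s)+\rho\varepsilon\omega-ws-y\big).
$$
We have $\|\psi_j\|_1\le C$ and $0\le\psi_j\le Ch^{-d}=o(\mu)$. Define
$$
k_j=\mu\mathbf 1_{A_j}-\psi_j,\qquad\ell_j(G)=\int\phi\,G\,k_j .
$$
For a set $U$ of obstacles, let $\Gamma_U$ be the indicator of $\Xi\setminus\bigcup_{l\in U}A_l$.

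We claim that almost surely, for all $p,\eta>0$ and all such sequences $h$,
$$
\limsup_{\varepsilon\to0}\ \max_{|U|\le p\mu}\ \frac1\mu\#\{j:|\ell_j(\Gamma_U)|>\eta\}\le Cp, \tag{14}
$$
with $C$ independent of $p$ and $\eta$. It suffices to treat rational $p,\eta$.

With $G=\phi\,\Gamma_U$, (11) gives $\ell_j(\Gamma_U)=\Psi_1(o_j)+\Psi_2(o_j)+O(\varepsilon)$, where
$$
\Psi_1=\Phi_I(G-G*\chi_{\varepsilon^\kappa}),\qquad\Psi_2=\Phi_I(G*\chi_{\varepsilon^\kappa}-G*\chi_h).
$$

Consider $\Psi_1$. There are at most $C\varepsilon^{-4d}$ possible rounded segments. So $G$ belongs to a *deterministic* family of at most $\varepsilon^{-5dp\mu}$ functions. For each member, (13) shows that every translate of $\{|\Psi_1|>\eta/3\}$ has $\mathsf M$-measure at most $\varepsilon^{\kappa/2}$ for small $\varepsilon$. Fix $(I,a)$. By (6), the probability that one of these sets contains more than $12dp\mu/\kappa$ of the points $o_j$ is at most
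$$
\varepsilon^{-5dp\mu}\,e^{2C_0\mu}\,\varepsilon^{6dp\mu}\le e^{-\mu}.
$$

The function $\Psi_2$ is $C\varepsilon^{-\kappa}$-Lipschitz, and $\|\Psi_2\|_2^2\le Ch$. Hence $\{|\Psi_2|>\eta/3\}$ lies in a union $B$ of grid cubes of side about $\varepsilon^{2\kappa}$, with $|B|\le Ch/\eta^2$. There are only $2^{C\varepsilon^{-1/2}}=e^{o(\mu)}$ unions of such cubes. By (6), with probability at least $1-e^{-\mu}$, every such union of small measure contains at most $C\mu/\log(1/|B|)$ of the points $o_j$. For our $B$ this is $o(\mu)$.

The Borel–Cantelli lemma now gives (14).

**Step 4. Sampling and analytic continuation.** Fix a realization of the gas. Let $G_p^j$ be the product $G_p$ without its $j$-th factor, and put $F_j(p)=\ell_j(G_p^j)$. We show that
$$
\frac1\mu\sum_j|F_j(p)|\to0\qquad\text{for every }p\in(0,1]. \tag{15}
$$

Put each obstacle $l$ in a random set $U$, independently, with probability $p_l=p\alpha_l$. Then $\ell_j(\Gamma_{U\setminus j})$ has mean $F_j(p)$. Changing the membership of $l\ne j$ changes it by at most
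$$
D_l=\int_{A_l}|k_j|\,\Gamma_{U\setminus\{j,l\}}\le\iota_j+Ch^{-d}/\mu .
$$
Moreover,
$$
\sum_{l\ne j}p_l\,\mathbb E_UD_l=\int|k_j|\sum_{l\ne j}p_l\mathbf 1_{A_l}\prod_{m\ne j,l}(1-p_m\mathbf 1_{A_m})\le\|k_j\|_1\le C,
$$
because the inner sum is the probability that exactly one obstacle of $U\setminus j$ covers $\xi$. The Efron–Stein inequality therefore gives
$$
\operatorname{Var}_U\ell_j(\Gamma_{U\setminus j})\le\sum_{l\ne j}p_l\,\mathbb E_UD_l^2\le C(\iota_j+h^{-d}/\mu).
$$

By (12) and Chebyshev's inequality, we can choose $U$ with $|U|\le Cp\mu$ such that $|\ell_j(\Gamma_{U\setminus j})-F_j(p)|\le\eta$ for all but $o(\mu)$ indices $j$. For $j\notin U$ we have $\Gamma_{U\setminus j}=\Gamma_U$. So (14) yields
$$
\limsup\frac1\mu\#\{j:|F_j(p)|>2\eta\}\le Cp\qquad(0<p<1,\ \eta>0). \tag{16}
$$

On the complex disc $|p-1|<1$ we have $|1-p\alpha_l|\le1$. Hence the polynomials $F_j$ are bounded there by a common constant. By Montel's theorem they lie in a compact metrizable space of holomorphic functions.

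Let $Q$ be any weak limit point of the measures $\mu^{-1}\sum_j\delta_{F_j}$. Letting $\eta\to0$ in (16) gives $Q\{F:F(p)\ne0\}\le Cp$. A nonzero holomorphic function has only countably many zeros, so
$$
Q\{F\not\equiv0\}=\frac1{p_0}\int_0^{p_0}Q\{F(p)\ne0\}\,dp\le Cp_0
$$
for every $p_0\in(0,1)$. Thus $Q$ is carried by the zero function, which proves (15).

**Step 5. Conclusion.** Pass to a further subsequence along which the retained parts of the empirical measures of the $S_\sigma$ converge. Let $\Lambda'_\sigma$ be the corresponding intensities, and put $\Lambda'=\sum\alpha_\sigma\Lambda'_\sigma$. By (10),
$$\Big\|\Lambda'-\sum_\sigma\alpha_\sigma\Lambda_\sigma\Big\|_1\le C_*\sqrt{\eta_0}.$$

For fixed $h$, weak convergence gives $\mu^{-1}\sum_j\alpha_j\psi_j\to\Lambda'*\chi_h$ boundedly. We can therefore let $h(\varepsilon)\to0$ so slowly that $\mu^{-1}\sum_j\alpha_j\psi_j\to\Lambda'$ in $L^1$. Using (15) and $\int_{A_j}\psi_j\le Ch^{-d}/\mu$, we obtain
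$$
-\frac d{dp}\int\phi\,G_p=\sum_j\alpha_j\int_{A_j}\phi\,G_p^j=\int\phi\,\Lambda'G_p+o(1),
$$
with an error bounded uniformly in $p\in(0,1]$.

Since $G_0=1$, every weak-$*$ limit point of $(p,\xi)\mapsto G_p(\xi)$ solves $G_p=1-\Lambda'\int_0^pG_{p'}\,dp'$. It therefore equals $e^{-p\Lambda'}$. Integrating the last display over $p$ gives $\int\phi\,G_1\to\int\phi\,e^{-\Lambda'}$. Letting $\eta_0\to0$ proves (9). ∎

## 4. Proof of Theorem 1

**(a)** First let $0\le H\le C(|\lambda|+\mathcal E_\lambda)$, with $H$ supported on one size $n$. A connected $\lambda$ is a $t$-cluster of $Z\cup\lambda$ exactly when it *avoids* $Z$, meaning that the two systems, evolving separately, stay more than $\varepsilon$ apart on $[0,t]$. Put
$$
W^\varepsilon=\int H(\lambda)\,\mathbf 1_{\lambda\text{ avoids }Z}\,\nu_t^\varepsilon(d\lambda),\qquad W=\Upsilon_t(H).
$$
These random variables are uniformly bounded. By Lemma 4 and dominated convergence,
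$$
W^\varepsilon=\int H(\lambda)\,\mathbf 1_{\lambda^\varepsilon\text{ avoids }Z}\,\nu_t(d\lambda)+o(1).
$$
Set $w=v_1(0)$, and fix the tree, $\Theta$, $\Omega$ and the differences $v_a(0)-w$. By Galilean invariance, $\lambda^\varepsilon$ is then a probe with parameter $(y,w)$. Apply Proposition 6 with $\rho=1$, all gas particles and all $k_\sigma=0$. Letting $K\to\infty$ and integrating over the fixed parameters gives $W^\varepsilon\to W$ in $L^2$.

Write $P^\varepsilon=\Pi_t^\varepsilon(H)$. Apply (3) twice, and drop the condition that the two clusters avoid each other. This gives
$$\mathbb E(P^\varepsilon)^2\le\mathbb E(W^\varepsilon)^2+O(1/\mu).$$

Let $\psi$ be a bounded Lipschitz function of finitely many integrals of bounded continuous functions. Adding a cluster that avoids $Z$ changes $\psi(\mathfrak m^\varepsilon)$ by $O(1/\mu)$. So (3) gives
$$
\mathbb E[P^\varepsilon\psi(\mathfrak m^\varepsilon)]=\mathbb E[W^\varepsilon\psi(\mathfrak m^\varepsilon)]+O(1/\mu).
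$$
Hence $\mathbb E[P^\varepsilon\psi(f)]\to\mathbb E[W\psi(f)]$. Since $W$ is a function of $f$, it can be approximated in $L^2$ by such variables $\psi(f)$. Thus $\mathbb E[P^\varepsilon W]\to\mathbb EW^2$. Together with the second moment bound, this shows that $P^\varepsilon\to W$ in $L^2$.

The case $t=0$ gives $\pi_0^\varepsilon\to f^0$ and $\mathcal N/\mu\to1$. Put $m_k(t)=\Upsilon_t(|\lambda|\mathbf 1_{|\lambda|\le k})$, and let $N_k(t)$ count the particles in $t$-clusters larger than $k$. Then
$$
N_k(t)/\mu\to1-m_k(t),\qquad\text{and}\qquad 1-m_k(t)\downarrow\theta(t)\ \text{ as }k\to\infty. \tag{17}
$$

Clusters larger than $k$ contribute at most $\|H\|_\infty\mathcal N/(k\mu)$ to $\Pi_t^\varepsilon(H)$. This settles bounded $H$. For $H$ of linear growth, use
$$
\Pi_t^\varepsilon\big((|\lambda|+\mathcal E_\lambda)\mathbf 1_{|\lambda|>k}\big)\le(1+L^2)N_k(t)/\mu+\pi_0^\varepsilon\big(|v|^2\mathbf 1_{|v|>L}\big).
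$$
The last term has expectation at most $\int_{|v|>L}|v|^2f^0$. Also $\Upsilon_t(|\lambda|+\mathcal E_\lambda)\le C_1$, by the case already proved. On $\{\theta(t)=0\}$, let $\varepsilon\to0$, then $k\to\infty$, then $L\to\infty$.

**(b)** For bounded continuous $\phi\ge0$,
$$
\int_0^T\Pi_s^\varepsilon\Big(\mathbf 1_{|\lambda|\le k}\sum_a\phi(s,z_a(s))\Big)ds\le\mathfrak m^\varepsilon(\phi).
$$
Letting $\varepsilon\to0$ and then $k\to\infty$ gives $g\le f$.

Let $\tau_*$ be the last collision time of $\lambda$, with $\tau_*=0$ for a singleton. Integrate the identity
$$
e^{-\Lambda_t(\lambda)}=e^{-\Lambda_{\tau_*}(\lambda)}-\int_{\tau_*}^t\sum_aR[f](\tau,z_a(\tau))\,e^{-\Lambda_\tau(\lambda)}\,d\tau
$$
against $H\nu_t$. Each term is bounded by $1$, so all the integrals are finite. The last term gives the loss term of (2).

In the first term on the right, singletons give $\Upsilon_0(H)$. For larger clusters, remove the last edge. The tree splits into an unordered pair of trees, which accounts for the factor $1/2$. The weight $\nu_t$ factorizes, and $\Lambda_{\tau_*}$ is additive. This gives the gain term, in which the Dirac mass fixes the translation variable of $\lambda'$. So (2) holds.

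Integrating the collision kernel in (2) over $\lambda',b,\omega$ gives $R[g](\tau,z_a)$, which is at most $R[f](\tau,z_a)$. The function $H=|\lambda|\mathbf 1_{|\lambda|\le k}$ is subadditive under merging. So (2) shows that $m_k$ is continuous and nonincreasing. Consequently $\theta=\inf_k(1-m_k)$ is nondecreasing and right-continuous.

If $\theta(t)=0$, then $g(s)$ and $f(s)$ both have mass $1$ for a.e. $s\le t$, so $g=f$. The two integrals in (2) then combine into one, with $H(\lambda\wedge\lambda')$ replaced by
$$H(\lambda\wedge\lambda')-H(\lambda)-H(\lambda').$$
This is the equation of [1]. We deduce the Boltzmann equation after proving (c).

**(c)** By (3) and Lemma 4, $\mathbb EN_k(t)/\mu\le\sum_{n>k}nC^nt^{n-1}$. Hence $\theta(t)=0$ for $t<1/C$.

Take $H=\mathbf 1_{|\lambda|\le k}$ in (2). Since $H(\lambda\wedge\lambda')\le H(\lambda)$, the gain term is at most half the loss term. As $\Upsilon_0(H)=1$, the loss term is at most $2$. Letting $k\to\infty$ gives
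$$
\int_0^T\!\!\int gR[f]\le2. \tag{18}
$$

Suppose $\eta=1-\theta(t)>0$. For a.e. $s\le t$, the function $g(s)$ has mass at least $\eta$. By (7), with $L=e^{C/\eta}$, the function $g'=g\mathbf 1_{f\le L}$ has mass at least $\eta/2$.

Put $\varrho=\int g'\,dv$. A velocity ball of volume $\varrho/(2L)$ carries at most half of $\varrho$, so $R[g']\ge c\varrho(\varrho/L)^{1/d}$. Jensen's inequality gives
$$
\int g(s)R[f](s)\ge cL^{-1/d}\eta^{2+1/d}\ge e^{-C'/\eta}.
$$
By (18), $t\le2e^{C'/\eta}$. This proves (c).

**The Boltzmann equation.** Suppose $\theta(t)=0$, and let $s\le t$ and $\phi$ be bounded. Use the closed equation at time $s$ with $H=\mathbf 1_{|\lambda|\le k}\sum_a\phi(z_a(s))$.

The case $\phi=1$ shows that pairs with $|\lambda|+|\lambda'|>k$ contribute at most $\|\phi\|_\infty(1-m_k(s))$, which tends to $0$. For the other pairs, $H(\lambda\wedge\lambda')-H(\lambda)-H(\lambda')$ involves only the two colliding particles and is bounded by $4\|\phi\|_\infty$. By (18), dominated convergence applies as $k\to\infty$. The result is the Duhamel form of the Boltzmann equation for $g=f$, tested against $\phi$. ∎

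## 5. Proof of Theorem 2

Assume $f^0>0$ and fix $t>0$. For $0<\delta<t/2$, put
$$I=[t-\delta,t],\qquad J=[t-\delta,t-\delta/2],\qquad n=3d+3 .$$
Let $S_1,S_2,S_3$ be sets of particles chosen measurably from $Z$. They need not be disjoint.

An $n$-particle configuration $\lambda$ is a *connector* for $Z$ if it is connected by time $t/2$ and the collisions of $Z\cup\lambda$ in $[0,t]$ are exactly:

- those of $Z$ alone;
- those of $\lambda$ alone;
- three more, which occur during $J$ and join $\lambda$ to $S_1$, $S_2$ and $S_3$ respectively.

Let $Y$ count the subsets $\lambda\subset Z$ that are connectors for $Z\setminus\lambda$, with the sets $S_a$ chosen from $Z\setminus\lambda$.

**Lemma 7.** For every $\eta>0$ and every $\delta<\delta_0(\eta,t)$ there is $c>0$, independent of the rule choosing the sets, such that
$$
\mathbb EY/\mu\ge c\,\mathbb P\big(|S_1|,|S_2|,|S_3|\ge\eta\mu\big)-o(1).
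$$

*Proof.* In Steps 1–3, all constants are deterministic and independent of $\delta$.

**Step 1. A family of test clusters.** Use the ordered tree in which $1$ collides with $2$, then $2$ with $3$, and then each of $1,2,3$ in turn collides with $d$ new particles. Define a probability $\mathsf P$ on its parameters by making the following choices independently.

- The point $y$ is uniform.
- The time $\tau_k$ is uniform in the $k$-th of $n-1$ equal subintervals of $(0,t/2)$.
- The pair $(V,\Omega)$ is uniform in a small neighbourhood of a point at which all $B_k>0$ and the last $d$ velocity jumps of each of $1,2,3$ are $Le_1,\dots,Le_d$.

The prescribed jumps can be arranged by choosing the directions and the velocities of the new particles. All speeds are bounded by some $K$.

For $a\le3$, let $y_a+w_as$ be the final line of particle $a$, and put $\xi_a=(y_a,w_a)$. The point $y_a$ depends on the last $3d$ times only through $-\sum\tau_k\Delta v_k$, summed over its own last $d$ jumps. For large $L$, the range of this sum covers the torus. Hence, conditionally on $(V,\Omega)$, the triple $(y_1,y_2,y_3)$ has a density between $1/C$ and $C$.

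For fixed $\Omega$, the final velocities are an orthogonal function of $V$. So $(\xi_1,\xi_2,\xi_3)$ has a bounded joint density. The same holds for the lines of $\lambda^\varepsilon$.

Since $f^0$ is positive and continuous, $\nu_t^\varepsilon\ge c\,\mathsf P$ on the set where $\lambda^\varepsilon$ is a true trajectory. By Lemma 4, that set has $\mathsf P$-probability tending to $1$.

**Step 2. Three encounters.** Fix a typical realization of the gas, and a subsequence along which all $|S_a|\ge\eta\mu$. Call a particle *quiet* if, during $I$, it has no collision and has speed at most $K_0$. By Lemma 5, for large $K_0$ and small $\delta$, each $S_a$ contains at least $\eta\mu/2$ quiet particles. Keep only those. Pass to a further subsequence along which their empirical measures converge, to limits $f_a\le f$. Set
$$
\Lambda^{(a)}(y,w)=\int_JR[f_a](s,y+ws,w)\,ds .
$$

By (7), a small velocity ball carries mass at most $\eta/4$ of $f(s)$. Hence $\int\Lambda^{(a)}(y,w)\,dy\ge2c_1\delta$ for every $|w|\le K$. The set $E=\{y:\Lambda^{(a)}(y,w)\ge c_1\delta\}$ then satisfies $c_1\delta\le C\delta\,\varpi(|E|)$ by (8). So $|E|\ge c_2>0$, and Step 1 gives
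$$
\mathsf P\big(\Lambda^{(a)}(\xi_a)\ge c_1\delta\text{ for }a=1,2,3\big)\ge c_3>0 .
$$

Call $\lambda$ *separated* if its particles are at mutual distances at least $r_0$ at time $t$. By Lemma 4(ii), for small $r_0$ this fails with probability at most $c_3/4$. Since $y$ is uniform, $\int\Lambda_t\,d\mathsf P\le C$. So $\Lambda_t\le4C/c_3$ except with probability $c_3/4$.

Let $\mathcal A$ be the event that:

- $\lambda$ is separated;
- each particle $a\le3$ of $\lambda^\varepsilon$ comes within $\varepsilon$ of exactly one particle $i_a\in S_a$ during $J$;
- there is no other encounter between $\lambda^\varepsilon$ and $Z$ in $[0,t]$.

Here the two systems evolve separately. Proposition 6 and Fubini's theorem give
$$
\lim\mathsf P(\mathcal A)=\int_{\text{separated}}e^{-\Lambda_t(\lambda)}\prod_{a\le3}\Lambda^{(a)}(\xi_a)\;d\mathsf P\ge c_4\delta^3. \tag{19}
$$

**Step 3. Secondary collisions.** Call a line $\xi\in\Xi$ *spoiled* if it strikes a quiet particle $i$ during $J$, and one of the two outgoing free trajectories comes within $\varepsilon$ of another particle of $Z$ before time $t$. We claim that
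$$
\limsup_{\varepsilon\to0}|\{\text{spoiled lines}\}|=o(\delta)\qquad\text{as }\delta\to0, \tag{20}
$$
with a deterministic bound.

Let $D_{i,s}$ be the set of velocities $|w|\le K+K_0$ for which the ray from $(s,x_i(s))$ comes within $2\varepsilon$ of another particle before time $t$. Spoiling at time $s$ requires an outgoing velocity in $D_{i,s}$. By (F2), for every $\alpha>0$, the set of incoming velocities and directions producing one has measure at most $\alpha+C_\alpha\int_{D_{i,s}}|w-v_i|\,dw$. Thus
$$
|\{\text{spoiled lines}\}|\le C\alpha\delta+C_\alpha\sum_{i\text{ quiet}}\frac{c_d}\mu\int_Jds\int_{D_{i,s}}|w-v_i|\,dw .
$$

The $i$-th summand is the measure of the lines that enter the $\varepsilon$-ball around $i$ at some $s\in J$ with velocity in $D_{i,s}$. Such a line comes within $3\varepsilon$ of $i$ and of another particle.

For lines of speed at most $K+K_0$, let $X$ count the particles met within $3\varepsilon$ during $I$. The sum above is then at most
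$$\int X\mathbf 1_{X\ge2}=\int X-|\{X=1\}| .$$
Put $\Lambda(y,w)=3^{d-1}\int_IR[f](s,y+ws,w)\,ds$. By (F1), $\limsup\int X\le\int\Lambda$. By Proposition 6, $|\{X=1\}|\to\int\Lambda e^{-\Lambda}$. Splitting according to whether $\Lambda\le\sqrt\delta$ and using (8), we get
$$
\limsup\int X\mathbf 1_{X\ge2}\le\int\Lambda(1-e^{-\Lambda})\le C\delta\big(\sqrt\delta+\varpi(C\sqrt\delta)\big).
$$
Since $\alpha$ is arbitrary, (20) follows.

**Step 4. Conclusion.** By (F1), the lines meeting some particle during $J$ have measure at most $C\delta+o(1)$. The three final lines have a bounded joint density. So the probability that $\mathcal A$ holds and one of them is spoiled has limit superior $o(\delta)\cdot\delta^2$. For small $\delta$, this is less than $c_4\delta^3/2$.

Suppose that $\mathcal A$ holds, no final line is spoiled, and $\lambda^\varepsilon$ is a true trajectory. Turn the three encounters into collisions. No collision of $Z$ is lost, because the particles $i_a$ are quiet. The outgoing trajectories meet no other particle of $Z$, because no line is spoiled. They stay within $C\delta$ of $x_a(t)$, so for small $\delta$, separation keeps them away from the rest of $\lambda$ and from the other outgoing pairs. Each outgoing pair moves apart and has no time to wind around the torus. Hence $\lambda^\varepsilon$ is a connector.

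We have shown that, almost surely,
$$
\liminf\Big(\mathsf P(\lambda^\varepsilon\text{ is a connector})-\tfrac12c_4\delta^3\,\mathbf 1_{\{\text{all }|S_a|\ge\eta\mu\}}\Big)\ge0 .
$$
Fatou's lemma and (3) finish the proof. ∎

We now apply Lemma 7 twice. In the collision graph of $Z$, contract each $(t-\delta)$-cluster to a vertex. Each connector counted by $Y$ is one such vertex, and deleting it leaves the collision graph of $Z\setminus\lambda$. We take $k>n$, and note that $\mathbb E\mathcal N\le\mu$ by (3).

**Large clusters merge.** Fix $s<t$, $\eta>0$ and a small $\delta<t-s$. Let $\mathcal B$ be the event that the particles in $s$-clusters larger than $k$ can be split into sets $S_1,S_2$, each of size at least $\eta\mu$, such that no $t$-cluster meets both. On $\mathcal B$, choose such sets and put $S_3=S_2$. Off $\mathcal B$, take the sets empty.

Call a vertex *heavy* if it contains more than $k$ particles. Each connector is adjacent to two heavy vertices that its deletion disconnects in the graph at time $t$. Choose one such pair for each connector. These pairs form a forest on the heavy vertices, since a cycle would join one pair without using its connector. Hence $Y\le\mathcal N/k$, and Lemma 7 gives
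$$\limsup\mathbb P(\mathcal B)\le1/(ck).$$

Off $\mathcal B$ we have $L_1(t)\ge N_k(s)-3\eta\mu$, since otherwise a greedy grouping of the $t$-clusters would produce the split. Use (17), and let $k\to\infty$, then $\eta\to0$, then $s\uparrow t$. This gives
$$
L_1(t)/\mu\ge\theta(t-)-o(1)\qquad\text{in probability}. \tag{21}
$$

**The function $\theta$ has no jump at $t$.** Fix $\eta>0$ and a small $\delta$, and let $s\in(t-\delta/2,t)$. Let $\mathcal B'$ be the event that there are three disjoint unions $S_1,S_2,S_3$ of $s$-clusters larger than $k$, each with at least $\eta\mu$ particles. Again take the sets empty off $\mathcal B'$.

In the graph at time $s$, each connector has three incident edges. Each of them is a bridge leading to more than $k$ particles. Choose a rooted spanning forest, and keep the vertices whose descendant subtree contains more than $k$ particles. The kept forest has at most $\mathcal N/k$ leaves, and each connector has at least two children in it. So again $Y\le\mathcal N/k$, and $\limsup\mathbb P(\mathcal B')\le1/(ck)$, with $c$ independent of $s$ and $k$.

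Suppose more than $4\eta\mu$ particles lie in $s$-clusters with sizes in $(k,k']$, for a fixed $k'$. Then $\mathcal B'$ holds for small $\varepsilon$, by greedy grouping. Using (17) and letting $k'\to\infty$, we obtain
$$
\mathbb P\big(1-\theta(s)-m_k(s)>4\eta\big)\le1/(ck).
$$
Let $s\uparrow t$, using the continuity of $m_k$, and then let $k\to\infty$. This gives $\mathbb P(\theta(t)-\theta(t-)>4\eta)=0$ for every $\eta>0$. Right-continuity and monotonicity were proved in Section 4.

Finally, $L_1(t)+L_2(t)\le N_k(t)+2k$ for every $k$. By (17), $(L_1+L_2)/\mu\le\theta(t)+o(1)$ in probability. Together with (21), this proves Theorem 2. ∎

## 6. Proof of Corollary 3

We use [4, Theorem 1]. Under the hypotheses of the corollary, it states that the rescaled correlation functions satisfy
$$
\big\|F_k^\varepsilon(s)-f(s)^{\otimes k}\,\mathbf 1_{\text{no overlap}}\big\|_{L^1}\le\varepsilon^{c}
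$$
for some $c>0$, uniformly in $s\le T$ and $k\le|\log\varepsilon|$.

The cases $k=1,2$ give $\pi_s^\varepsilon(\phi)\to\int\phi f(s)$ in $L^2$ for bounded $\phi$, uniformly in $s$. So every sequence is convergent with limit $f$, and Theorems 1 and 2 apply.

In the global case, $\theta$ is deterministic, continuous and nondecreasing. By Theorem 1(c), $t_c=\max\{t:\theta(t)=0\}$ is positive and finite. The assertions for $t\le t_c$ follow from Theorems 1 and 2. For $t>t_c$, Theorem 2 gives the unique giant cluster. Moreover $\Upsilon_t$ is the only possible limit of $\Pi_t^\varepsilon$, while
$$\Pi_t^\varepsilon(|\lambda|)=\mathcal N/\mu\to1>\Upsilon_t(|\lambda|). \qquad∎$$

**Example.** At equilibrium, $f^0=M$, invariance of the Gibbs measure gives $f=M$ in every dimension $d\ge2$, without using [4]. The phase transition therefore occurs, and (18) gives $t_c\le2/\int MR[M]$. That is, the critical time is at most two mean free times.
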